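\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{{\mathrm H}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\Hom}{{\mathrm{Hom}}}
\newcommand{\Gal}{{\mathrm{Gal}}}
\newcommand{\tors}{{\mathrm{tors}}}
\newcommand{\Qlb}{\overline{\Q}_l}
\newcommand{\dia}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Kamienny's criterion in an almost linear range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any level $N$, we prove that the translates of the {\it winding element} of $X_1(N)$ by Hecke and diamond operators are linearly independent, in every characteristic, in a range which is linear in $N$ up to a logarithmic factor. The known results, which concern $X_0(N)$, do not go beyond $\sqrt N$. As a consequence, the torsion of elliptic curves obeys an almost linear bound in the degree $d$ over a large class of number fields. For instance, if a prime $l\le d+1$ is totally ramified, every torsion point of prime order has order $O(d\log\log d)$. Our method is to follow the Manin relations along the Euclidean algorithm and to count the paths on which an unwanted congruence occurs.
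\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $N\ge5$, and let $\partial_N$ be the set of cusps of the modular curve $X_1(N)$. The free abelian group $H=\HH_1(X_1(N),\partial_N,\Z)$ carries the Hecke operators $T_m$, for $m\ge1$, and the diamond operators $\dia\beta$, for $\beta\in G_N=(\Z/N\Z)^*/\{\pm1\}$. By the {\it winding element} we mean the class $e=\{0,\infty\}\in H$ of the imaginary axis.

Kamienny \cite{Kam}, extending a method of Mazur \cite{Maz}, related the torsion of elliptic curves over number fields of degree $d$ to the linear independence of $T_1,\dots,T_d$ on a quotient of rank zero of $J_0(N)$. Merel \cite{Mer96} proved the uniform boundedness theorem by establishing this independence on the winding element. Parent \cite{Par00} carried the criterion over to $X_1(N)$. A divisor may then be spread over several rational cusps, and one has to consider all the families
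\begin{equation}\label{family}
\bigl(T_m\dia\beta e\bigr)_{\beta\in G_N,\ 1\le m\le d_\beta},
\end{equation}
where the $d_\beta$ are non-negative integers. We call $D=\sum_\beta d_\beta$ the {\it size} of such a family. The problem is to prove their independence, modulo a given prime, for sizes as large as possible. The order of a torsion point is expected to be at most $d^{1+o(1)}$, so that the range one needs is $D=N^{1-o(1)}$.

Let us compare this with what is known. For $X_0(N)$ with $N$ prime, Merel obtained the independence of $T_1e,\dots,T_de$ in characteristic zero when $N/(\log N)^4>\max(d^8,400d^4)$. Oesterl\'e proved a version modulo primes, for which we refer to \cite{DKSS}. Parent \cite{Par99} treated every characteristic when $N$ is a prime power and $N\gg d^6$. By analytic means, VanderKam \cite{VdK} reached $N\gg_\delta d^{2+\delta}$ in characteristic zero, and this was extended to higher weights in \cite{BM}. The recent proof of Merel's theorem by Yap \cite{Yap} also takes place on $X_0(N)$. The criterion for $X_1(N)$ has been checked by computer, level by level \cite{Par00,DKSS}. We know of no general result showing that it holds in a longer range than the criterion for $X_0(N)$.

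\begin{thm}\label{independence}
There is an absolute constant $\epsilon>0$ with the following property. A family \eqref{family} of size $D$ is linearly independent in $H\otimes k$, for every field $k$, in each of the following cases:

1) $D\le \epsilon N/\log N$;

2) $N$ is prime and $D\le\epsilon N/\log\log N$.
\end{thm}

The theorem is obtained by combining Proposition \ref{nopair} and Proposition \ref{pair}. The idea of turning a linear relation into a function which is constant along paths in the graph of Manin symbols is taken from Parent \cite{Par99}. We add two ingredients. On $X_1(N)$, most of the cusps of width $N$ are not touched by the relation at all, so that it suffices to lead a path to one of them. And the paths given by the Euclidean algorithm which fail to do so can be counted by means of a lattice in the plane.

We come to elliptic curves. For a number field $K$ of degree $d$, Hindry and Silverman \cite{HS} proved that $\#E(K)_\tors\ll d\log d$ when $j(E)$ is integral, and raised the question of a bound $d\log\log d$. Clark and Pollack \cite{CP} established the latter for curves with complex multiplication. For arbitrary curves the published bounds are exponential in $d$. The next theorem makes no assumption on the curve, and a local assumption on the field. For a prime number $l$, denote by $\nu_l(K)$ the largest norm of a prime ideal of $K$ above $l$.

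\begin{thm}\label{torsion}
Let $E$ be an elliptic curve over a number field $K$ of degree $d$, and let $l$ be a prime number.

1) If $E(K)$ contains a point of prime order $p$, then
\[
p\le\max\Bigl(\bigl(1+\sqrt{\nu_l(K)}\bigr)^2,\ C\,d\log\log 3d\Bigr),
\]
where $C$ is an absolute constant.

2) If each completion of $K$ above $l$ contains at most $w$ roots of unity, then
\[
\#E(K)_\tors\le C(w)\,d\,(\log 3d)^3,
\]
where $C(w)$ depends only on $w$. If one assumes only that $\nu_l(K)\le w$, the same bound holds for the part of $E(K)_\tors$ prime to $l$.
\end{thm}

The ramification indices above $l$ are not restricted. In the extreme case we get:

\begin{cor}
If a prime $l\le d+1$ is totally ramified in $K$, the torsion points of prime order on elliptic curves over $K$ have order $O(d\log\log 3d)$. If $d$ is odd and $2$ is totally ramified in $K$, then $\#E(K)_\tors=O(d(\log 3d)^3)$ for every elliptic curve $E$ over $K$. The implied constants are absolute.
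\end{cor}

We do not prove the conjectured bound over all number fields. What we settle, up to logarithmic factors and for every $K$, is the case to which Kamienny's criterion is addressed, that of a point of $X_1(N)$ whose conjugates all reduce to rational cusps modulo $l$ (Proposition \ref{cuspidal}). The assumptions of Theorem \ref{torsion} serve to reduce to that case. All the constants in this article are effectively computable.

\section{Manin symbols and Hecke operators}

Let $P_N$ be the set of pairs $(u,v)\in(\Z/N\Z)^2$ of order $N$. For $(u,v)\in P_N$, put $\xi(u,v)=\{g0,g\infty\}\in H$, where $g\in\SL_2(\Z)$ has bottom row congruent to $(u,v)$. We set $\xi(u,v)=0$ if $(u,v)\notin P_N$. One has $e=\xi(0,1)$ and $\dia\beta\xi(u,v)=\xi(\beta u,\beta v)$.

By a theorem of Manin \cite{Man}, the map $\xi:\Z[P_N/\{\pm1\}]\to H$ is onto, and its kernel is generated by the elements
\begin{equation}\label{manin}
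[u,v]+[v,-u]\qquad\text{and}\qquad[u,v]+[v,-u-v]+[-u-v,u].
\end{equation}

The operators $T_m$ and $\dia\beta$ are adjoint, under integration, to the usual operators on the space $S_2$ of cusp forms of weight $2$ for $\Gamma_1(N)$. Merel's formula \cite[Theorem 2 and Proposition 20]{Mer94} reads, for every $m\ge1$,
\[
T_m\xi(u,v)=\sum_{\substack{a>b\ge0,\ d>c\ge0\\ ad-bc=m}}\xi(au+cv,\,bu+dv).
\]
In this sum $m\ge ad-(a-1)(d-1)=a+d-1$. Hence $d\le m$, and the terms with $d=m$ are those with $a=1$, $b=0$ and $0\le c<m$. There are therefore integers $h_m(x,y)$ such that
\begin{equation}\label{top}
T_m\dia\beta e=\sum_{0\le x<m}\xi(\beta x,\beta m)+\sum_{0\le x<y<m}h_m(x,y)\,\xi(\beta x,\beta y).
\end{equation}
Their values will play no role.

\section{The function $\psi$ attached to a relation}\label{psi}

In sections \ref{psi} to \ref{choice} we suppose given a field $k$ and a non-trivial relation
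\begin{equation}\label{relation}
\sum_{\beta\in G_N}\sum_{m=1}^{d_\beta}\gamma_{\beta,m}\,T_m\dia\beta e=0
\end{equation}
in $H\otimes k$. We may lower the $d_\beta$ until $\gamma_{\beta,d_\beta}\ne0$ whenever $d_\beta>0$. After applying a diamond operator, we may assume that $d_1$ is the largest of the $d_\beta$. Put
\[
n=d_1,\qquad \gamma=\gamma_{1,n}\ne0,\qquad D=\sum_\beta d_\beta .
\]
The boundary of $\dia\beta e$ is $\dia\beta(\infty)-\dia\beta(0)$. The cusps $\dia\beta(\infty)$ are distinct from each other and from the cusps $\dia{\beta'}(0)$. So the $\dia\beta e$ are independent, and $n\ge2$.

Let $B\subset(\Z/N\Z)^*$ be a set of representatives, containing $1$, of the classes $\beta$ with $d_\beta>0$. For $\beta\in B$, the {\it box} of $\beta$ is the set of pairs $(\beta x',\beta y')\in(\Z/N\Z)^2$, where $x'$ and $y'$ are integers with $|x'|,|y'|\le d_\beta$.

When we substitute \eqref{top} in \eqref{relation}, we obtain an element of $k[P_N/\{\pm1\}]$ in the kernel of $\xi$. We regard it as an even function $\lambda:P_N\to k$, and we set
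\[
\kappa(u,v)=\lambda(u,v)-\lambda(v,-u).
\]
Both $\lambda$ and $\kappa$ vanish outside the boxes. By \eqref{manin} we can write $\lambda=\psi+\psi'$, where $\psi$ and $\psi'$ are even, $\psi'(u,v)=\psi'(v,-u)$ and
\begin{equation}\label{three}
\psi(u,v)=\psi(v,-u-v)=\psi(-u-v,u).
\end{equation}
Thus $\kappa(u,v)=\psi(u,v)-\psi(v,-u)$. Applying \eqref{three} to the pair $(v,-u)$, we get
\begin{equation}\label{step}
\kappa(u,v)=\psi(u,v)-\psi(u,v-u)=\psi(u,v)-\psi(u-v,v).
\end{equation}

\begin{definition}
An element $z$ of $\Z/N\Z$ is {\it free} if it is invertible and is not of the form $\beta x'$ with $\beta\in B$ and $|x'|\le d_\beta$.
\end{definition}

At most $2D$ invertible elements are not free. If $z$ is free, so is $-z$.

\begin{lemma}\label{free}
The function $\psi$ takes the same value at all the pairs which have a free coordinate.
\end{lemma}

\begin{proof}
Let $z$ be free. For every $v$, the pairs $(z,v)$ and $(v,z)$ lie in no box. By \eqref{step}, the functions $v\mapsto\psi(z,v)$ and $v\mapsto\psi(v,z)$ are invariant under translation by $z$. Since $z$ is invertible, they are constant. If $z$ and $z'$ are free, the constants $\psi(z,\cdot)$ and $\psi(\cdot,z')$ are both equal to $\psi(z,z')$.
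\end{proof}

The relations \eqref{three} and \eqref{step} persist when a constant is subtracted from $\psi$. We assume from now on that {\it $\psi$ vanishes at the pairs which have a free coordinate}.

\section{Euclidean paths}

A triple $(a,b,c)$ of positive integers is {\it admissible} if
\[
3an\le N,\qquad b<3a,\qquad c<n,\qquad \gcd(a,b)=\gcd(c,n)=1.
\]
Its {\it endpoint} is the integer $z=ac+bn$. Starting from $(x,y;s,t)=(c,n;a,b)$, we apply the rule
\[
(x,y;s,t)\longmapsto
\begin{cases}
(x,\,x+y;\,s-t,\,t)&\text{if } s>t,\\
(x+y,\,y;\,s,\,t-s)&\text{if } s<t,
\end{cases}
\]
until $s=t=1$. The successive pairs $(x,y)$, including the first one, form the {\it path} of the triple. At each stage there is a matrix $M\in\SL_2(\Z)$ with non-negative entries such that
\begin{equation}\label{matrix}
(x,y)=(c,n)M\qquad\text{and}\qquad M\begin{pmatrix}s\\ t\end{pmatrix}=\begin{pmatrix}a\\ b\end{pmatrix}.
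\end{equation}
In particular $x$ and $y$ are coprime and $sx+ty=z$. The last pair of the path satisfies $x+y=z$, and every pair but the first satisfies $\max(x,y)>n$.

\begin{definition}
A pair of integers $(x,y)$ is {\it obstructed} if there exist $\beta\in B$ and integers $x'$, $y'$ such that
\begin{equation}\label{obstruction}
(x,y)\equiv(\beta x',\beta y')\pmod N,\qquad |x'|,|y'|\le d_\beta,\qquad xy'\ne x'y.
\end{equation}
An admissible triple is {\it obstructed} if its path contains an obstructed pair. An integer $c$ is {\it good} if there is an admissible triple $(a,b,c)$ which is not obstructed and whose endpoint is free modulo $N$.
\end{definition}

\begin{lemma}\label{good}
If $c$ is good, one has
\[
\psi(c,n)=\psi(n,c)=0,\qquad\kappa(c,n)=\gamma,\qquad\kappa(n,c)=0.
\]
\end{lemma}

\begin{proof}
Choose a triple $(a,b,c)$ as in the definition, with endpoint $z$. Let $(x,y)$ be a pair of its path, and let $(x_1,y_1)$ be one of the pairs $(\pm x,\pm y)$, $(\pm y,\pm x)$. Then $(x_1,y_1)$ is not obstructed either. Suppose that $(x_1,y_1)\equiv(\beta x',\beta y')$ with $\beta\in B$ and $|x'|,|y'|\le d_\beta$. As $x_1$ and $y_1$ are coprime, $(x',y')$ is a non-zero integral multiple of $(x_1,y_1)$. Since $d_\beta\le n\le\max(x,y)$, this forces
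\begin{equation}\label{forced}
(x,y)=(c,n),\qquad\beta=1,\qquad (x',y')=(x_1,y_1).
\end{equation}

Consequently $\kappa(x,y)=\kappa(y,x)=0$ for every pair of the path except the first. By \eqref{step}, the values $\psi(x,y)$ and $\psi(y,x)$ do not change along the path. At the last pair, \eqref{three} gives $\psi(x,y)=\psi(y,-z)=0$ and $\psi(y,x)=\psi(x,-z)=0$. Hence $\psi(c,n)=\psi(n,c)=0$.

The terms of \eqref{top} are all of the form $\xi(\beta x',\beta y')$ with $0\le x'<y'\le m$. By \eqref{forced}, none of them contributes to $\lambda(n,-c)$, $\lambda(n,c)$ or $\lambda(c,-n)$. The only one which contributes to $\lambda(c,n)$ is the term $\xi(c,n)$ of $T_ne$. This gives the two values of $\kappa$.
\end{proof}

\begin{prop}\label{nopair}
There is no integer $c$ such that $c$ and $n-c$ are both good.
\end{prop}

\begin{proof}
For such an integer, Lemma \ref{good} and \eqref{step} would give
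\[
\gamma=\kappa(c,n)=-\psi(c,n-c)=\kappa(n,n-c)=0.\qedhere
\]
\end{proof}

\section{The number of obstructed paths}

\begin{prop}\label{count}
For each $a$, at most $32D$ admissible triples $(a,b,c)$ are obstructed.
\end{prop}

\begin{proof}
Fix $a$ with $3an\le N$, and fix $\beta\in B$. We shall show that there are at most $32d_\beta$ triples $(a,b,c)$ whose path contains a pair $(x,y)$ satisfying \eqref{obstruction} for this $\beta$.

Given such a pair, let $M$, $s$, $t$ be as in \eqref{matrix} and put $(c',n')=(x',y')M^{-1}$. Then
\begin{equation}\label{back}
(c,n)\equiv(\beta c',\beta n')\pmod N,\qquad cn'-c'n=xy'-x'y\ne0.
\end{equation}
If $(m_1,m_2)$ is the first row of $M$, we have $n'=m_1y'-m_2x'$ and $m_1+m_2\le m_1s+m_2t=a$. Hence
\begin{equation}\label{nprime}
|n'|\le ad_\beta\le an<N/2.
\end{equation}
Together with the congruence $\beta n'\equiv n$, this shows that $n'$ is not zero and {\it depends only on $\beta$}. Moreover $s+t\le a+b<4a$, so that
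\begin{equation}\label{strip}
|ac'+bn'|=|sx'+ty'|\le4ad_\beta.
\end{equation}
As $b<3a$, we deduce that $|c'|\le4d_\beta+3|n'|$, and then that
\[
0<|cn'-c'n|\le4n(d_\beta+|n'|).
\]

We first count the possible pairs $(c,c')$. By \eqref{back}, the vectors $(c,c')$ and $(n,n')$ belong to the lattice
\[
\Lambda=\{(u,u')\in\Z^2:\ u\equiv\beta u'\!\!\pmod N\},
\]
which has index $N$ in $\Z^2$. Write $(n,n')=g\omega$, where $g\ge1$ and $\omega$ is primitive in $\Lambda$. The determinant $cn'-c'n$ is a non-zero multiple of $gN$, so it takes at most $8n(d_\beta+|n'|)/(gN)$ values. The vectors of $\Lambda$ which give one of these values form a coset of $\Z\omega$. The first coordinate of $\omega$ being $n/g$, exactly $g$ of them have their first coordinate in $[0,n)$. The number of pairs $(c,c')$ is therefore at most
\[
8n(d_\beta+|n'|)/N.
\]

Now fix $(c,c')$. There are at most $3a$ values of $b$. By \eqref{strip} and \eqref{nprime}, there are also at most $1+8ad_\beta/|n'|\le9ad_\beta/|n'|$ of them. Hence the number of triples is at most
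\[
\frac{8n}{N}\Bigl(d_\beta\cdot3a+|n'|\cdot\frac{9ad_\beta}{|n'|}\Bigr)=\frac{96\,an}{N}\,d_\beta\le32d_\beta.\qedhere
\]
\end{proof}

\section{Linear independence}\label{choice}

In view of Proposition \ref{nopair}, the next statement shows that the relation \eqref{relation} cannot exist, and so proves Theorem \ref{independence}. We write $\phi$ for Euler's function, and we use the bound $\phi(m)/m\gg1/\log\log 3m$.

\begin{prop}\label{pair}
Suppose that $\epsilon$ is small enough and that $D$ satisfies one of the two conditions of Theorem \ref{independence}. Then there is an integer $c$ such that $c$ and $n-c$ are both good.
\end{prop}

\begin{proof}
Since $2\le n\le D$, both $N$ and $N/n$ are as large as we please when $\epsilon$ is small.

\smallskip
{\it Case 1).} Put $Y=N/(6n)$, so that $Y\ge(\log N)/(6\epsilon)$. By Chebyshev's estimates, the product of the primes in $(Y,2Y]$ is at least $\exp(Y/2)$, which exceeds $N^2$. One of these primes, say $a$, does not divide $nN$. We have $N/6<an\le N/3$.

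Let $Z$ be the set of integers $z$ with $an<z<3an$ such that $z(4an-z)$ is prime to $anN$. Each $z\in Z$ can be written in a unique way as $ac+bn$ with $0<c<n$. Then $0<b<3a$ and $\gcd(a,b)=\gcd(c,n)=1$, so $z$ is the endpoint of an admissible triple $(a,b,c)$. The involution $z\mapsto4an-z$ preserves $Z$ and changes $c$ into $n-c$.

The definition of $Z$ excludes at most two residue classes modulo each prime factor of $anN$, and at most one class modulo $2$. Let $j$ be the number of these prime factors. As $anN\le N^2$, we have $3^j\ll\sqrt N$. The inclusion-exclusion formula gives
\[
\#Z\ \ge\ an\prod_{p\mid anN,\ p>2}\Bigl(1-\frac2p\Bigr)-3^j\ \gg\ \frac{N}{(\log\log N)^2}.
\]
Thus $\#Z>68D$ when $\epsilon$ is small. The elements of $Z$ are invertible and distinct modulo $N$, so at most $2D$ of them are not free. By Proposition \ref{count}, at most $32D$ of them come from an obstructed triple. Hence there is $z\in Z$ such that neither $z$ nor $4an-z$ is among these $34D$ exceptions. The corresponding integers $c$ and $n-c$ are good.

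\smallskip
{\it Case 2).} Here we let $a$ vary. Put $a_0=\lfloor N/(3n)\rfloor\ge N/(6n)$, and consider the admissible triples with $1\le b\le a\le a_0$. Each $c$ prime to $n$, with $0<c<n$, occurs in $\sum_{a\le a_0}\phi(a)\ge a_0^2/4$ of them. Their endpoints lie in $(0,N)$, and so are invertible modulo the prime $N$.

A given integer $z$ is the endpoint of at most $a_0$ of these triples. Indeed, let $g=\gcd(z,n)$. If $z=ac+bn$, then $\gcd(a,n)=g$, which leaves at most $a_0/g$ values of $a$. For each of them the congruence $ac\equiv z\pmod n$ leaves at most $g$ values of $c$, and $b$ is then determined.

So at most $2Da_0$ triples have an endpoint which is not free. By Proposition \ref{count}, at most $32Da_0$ are obstructed. Among the $\phi(n)$ values of $c$, the number of those which are not good is therefore at most
\[
\frac{34Da_0}{a_0^2/4}\le\frac{816\,nD}{N}.
\]
This is less than $\phi(n)/2$ when $\epsilon$ is small. Hence the set of good integers meets its image under $c\mapsto n-c$.
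\end{proof}

\begin{remark}
For $N$ prime, the proof shows that a relation as in section \ref{psi} satisfies $D\ge N\phi(n)/(1632\,n)$. The factor $\log\log N$ is due only to the ratio $n/\phi(n)$.
\end{remark}

\section{Cusp forms attached to the winding element}\label{forms}

Let $r$ be the smallest prime which does not divide $N$. One has $r\ll\log N$, and $r=2$ if $N$ is prime. As in Drinfeld's argument \cite{Dri}, we remove the boundary of $e$ by means of $T_r$. This operator sends a cusp $(x)$ to $\dia r(rx)+\sum_{i=0}^{r-1}((x+i)/r)$. Since $(i/r)=\dia r(0)$ for $0<i<r$, we have
\[
T_r(\infty)=(r+\dia r)(\infty),\qquad T_r(0)=(1+r\dia r)(0).
\]
Consequently $\theta e$ belongs to $\HH_1(X_1(N),\Z)$, where
\[
\theta=(T_r-r-\dia r)(T_r-1-r\dia r).
\]

Denote by $D(N)$ the bound of Theorem \ref{independence}. It is $\epsilon N/\log\log N$ if $N$ is prime, and $\epsilon N/\log N$ otherwise.

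\begin{prop}\label{theta}
If $3r^2\sum_\beta d_\beta\le D(N)$, the classes $T_m\dia\beta\theta e$, for $\beta\in G_N$ and $1\le m\le d_\beta$, are linearly independent in $H\otimes k$ for every field $k$.
\end{prop}

\begin{proof}
We use the identity $T_mT_r=T_{mr}+r\dia rT_{m/r}$, in which the last term is omitted if $r\nmid m$. It expresses $T_m\dia\beta\theta$ as the sum of $T_{mr^2}\dia\beta$ and of an integral combination of operators $T_{m'}\dia{\beta r^i}$ with $m'<mr^2$ and $0\le i\le2$. A non-trivial relation between the $T_m\dia\beta\theta e$ thus becomes a relation in a family \eqref{family} of size at most $3r^2\sum d_\beta$. By looking at the largest $m$ which occurs, one sees that the new relation is non-trivial. This contradicts Theorem \ref{independence}.
\end{proof}

From now on $X$ is the model of $X_1(N)$ over $\Q$ which classifies elliptic curves endowed with an embedding of $\mu_N$ (see \cite{DI} and \cite[\S2]{DKSS}). The cusp $\infty$ and the diamond operators are defined over $\Q$. So is the differential $\omega_f=f\,dq/q$, whenever $f\in S_2$ has rational Fourier coefficients. Let $J$ be the Jacobian of $X$.

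Let $\T$ be the ring generated by the Hecke and diamond operators. It acts faithfully on $S_2$ and on $\HH_1(X_1(N),\Z)$. The diamond operators and the $T_m$ with $m$ prime to $N$ generate in $\T\otimes\Q$ a product of number fields, indexed by the Galois orbits of newforms $g$ of level dividing $N$. The vanishing of $L(g,1)$ depends only on the orbit \cite{Shi}. Let $\pi$ be the idempotent attached to the orbits for which $L(g,1)=0$, and let $A$ be the quotient of $J$ by the image of a non-zero multiple of $\pi$ lying in $\T$.

The abelian variety $A$ is isogenous over $\Q$ to a product of abelian varieties attached to newforms with $L(g,1)\ne0$. By Kato's theorem \cite[Corollary 14.3]{Kato}, {\it the group $A(\Q)$ is finite}.

\begin{prop}\label{frho}
Let $\rho\in\Hom(H,\Z)$. There is a form $f\in S_2$ such that, for all $\beta\in G_N$,
\[
\dia\beta f=\sum_{m\ge1}\rho(T_m\dia\beta\theta e)\,q^m .
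\]
The differential $\omega_f$ is the pullback of an invariant differential on $A$.
\end{prop}

\begin{proof}
The pairing $(T,f)\mapsto a_1(Tf)$ identifies $\Hom(\T,\Z)$ with the group of cusp forms with integral coefficients \cite[\S12.4]{DI}. Let $f$ correspond to $T\mapsto\rho(T\theta e)$. The formula follows, because $a_m(\dia\beta f)=a_1(T_m\dia\beta f)$.

The space $\pi S_2$ is spanned by forms $g(iz)$, where $i$ is a positive integer and $g$ is a newform with $L(g,1)=0$. Their integrals over $e$ vanish. So every holomorphic differential has integral zero over $\pi\theta e\in\HH_1(X_1(N),\Q)$, and $\pi\theta e=0$. Hence $\pi f=0$, which is the second assertion.
\end{proof}

\section{Points which reduce to the rational cusps}

Let $E$ be an elliptic curve over a number field $K$ of degree $d$. For a finite place $v$, let $E_0(K_v)$ be the group of points with non-singular reduction. We say that a torsion point $P\in E(K)$ is {\it transverse at $l$} if, for every $v$ above $l$, the curve $E$ has split multiplicative reduction at $v$ and $\Z P\cap E_0(K_v)=0$. In terms of Tate's uniformization $E(K_v)=K_v^*/q^\Z$, the last condition says that no non-zero multiple of $P$ is the class of a unit.

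\begin{prop}\label{cuspidal}
Suppose that $P\in E(K)$ has order $N\ge5$ and is transverse at some prime $l$. Then $6r^2d>D(N)$. In particular $N\ll d(\log3d)^3$, and $N\ll d\log\log3d$ if $N$ is prime. The implied constants are absolute.
\end{prop}

This is the formal immersion argument of Mazur, Kamienny and Parent \cite{Maz,Kam,Par00}. We write it with $l$-adic integrals, so as to include the cases $l=2$ and $l\mid N$.

\begin{proof}
For $q\in\Qlb$ with $0<|q|<1$, let $x(q)\in X(\Qlb)$ be the point given by the Tate curve $\Qlb^*/q^\Z$ with its natural embedding of $\mu_N$. Put $x(0)=\infty$. This parametrizes an open disc of $X$, defined over $\Q_l$. On an open disc, the integrals defined by the logarithm of $J$ are computed by integrating power series term by term \cite[\S3]{KRZB}. Thus, if $f=\sum a_mq^m\in S_2$ has rational coefficients,
\begin{equation}\label{integral}
\int_\infty^{x(q)}\omega_f=\sum_{m\ge1}\frac{a_m}{m}\,q^m.
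\end{equation}

The Weil pairing identifies the subgroup $E[N]/\Z P$ of $E/\Z P$ with $\mu_N$. This defines a point $x\in X(K)$. Let $\tau$ be one of the $d$ embeddings of $K$ in $\Qlb$. Since $P$ is transverse, the inverse image of $\Z\,\tau(P)$ in $\Qlb^*$ contains no unit other than $1$. It is therefore equal to $q_\tau^\Z$, with $0<|q_\tau|<1$. The curve $\tau(E/\Z P)$ is $\Qlb^*/q_\tau^\Z$, and its subgroup $\tau(E[N]/\Z P)$ is the image of the $N$-th roots of unity. Hence
\[
\tau(x)=\dia{\beta_\tau}\,x(q_\tau)
\]
for some $\beta_\tau\in G_N$. The point $\tau(x)$ determines $q_\tau$ through its $j$-invariant. It also determines $\beta_\tau$, since the only automorphisms of a Tate curve are $\pm1$. So $q_{\sigma\tau}=\sigma(q_\tau)$ and $\beta_{\sigma\tau}=\beta_\tau$ for $\sigma\in\Gal(\Qlb/\Q_l)$. It follows that the polynomials
\[
Q_\beta(U)=\prod_{\beta_\tau=\beta}(1-q_\tau U)
\]
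belong to $1+lU\Z_l[U]$. The sum of their degrees is $d$.

Let $l^h$ be the largest power of $l$ which divides all the $Q_\beta-1$, and write $Q_\beta=1+l^hR_\beta$. Consider the series
\[
\sum_{m\ge1}\gamma_{\beta,m}U^m=l^{-h}\log Q_\beta(U)=\sum_{i\ge1}(-1)^{i-1}\frac{l^{h(i-1)}}{i}R_\beta(U)^i .
\]
For $i\ge2$ the number $l^{h(i-1)}/i$ lies in $l\Z_l$, except when $l^h=i=2$. Hence the series has coefficients in $\Z_l$. Modulo $l$ it is congruent to $R_\beta$ if $l^h\ne2$, and to $R_\beta(1+R_\beta)$ if $l^h=2$. As $R_\beta(0)=0$, we see that the $\gamma_{\beta,m}$ are not all divisible by $l$, and that $l$ divides $\gamma_{\beta,m}$ for $m>2\deg Q_\beta$. Note also that
\[
\gamma_{\beta,m}=-l^{-h}\sum_{\beta_\tau=\beta}q_\tau^m/m,
\]
which tends to $0$ as $m$ grows.

The divisor $\sum_\tau\bigl((\tau(x))-\dia{\beta_\tau}(\infty)\bigr)$ has degree zero and is defined over $\Q$. Its image in the finite group $A(\Q)$ has logarithm zero. Let us integrate over this divisor the differential attached by Proposition \ref{frho} to $\rho\in\Hom(H,\Z)$. By \eqref{integral} we find
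\[
\sum_{\beta\in G_N}\sum_{m\ge1}\gamma_{\beta,m}\,\rho(T_m\dia\beta\theta e)=0
\]
in $\Z_l$. Since $H$ is free and $\rho$ is arbitrary, reduction modulo $l$ gives a non-trivial relation
\[
\sum_{\beta\in G_N}\ \sum_{m=1}^{2\deg Q_\beta}\gamma_{\beta,m}\,T_m\dia\beta\theta e=0
\]
in $H/lH$. By Proposition \ref{theta}, we have $6r^2d>D(N)$. The last assertions follow from the bounds for $r$ given in section \ref{forms}.
\end{proof}

\section{The torsion bounds}

It remains to deduce Theorem \ref{torsion}. Let $v$ be a place of $K$ above $l$, and let $E_1(K_v)$ be the kernel of reduction. We use the following facts \cite[Chapters IV, V and VII]{Sil}. The group $E_1(K_v)$ is a pro-$l$ group, of index at most $(1+\sqrt{\nu_l(K)})^2$ in $E_0(K_v)$. The index of $E_0(K_v)$ in $E(K_v)$ is at most $4$, unless the reduction is split multiplicative.

\begin{proof}[Proof of part 1)]
Let $P$ have prime order $p>(1+\sqrt{\nu_l(K)})^2$. Then $p>l$ and $p>5$. For every $v$ above $l$, the point $P$ does not lie in $E_0(K_v)$, and so the reduction at $v$ is split multiplicative. Thus $P$ is transverse at $l$, and Proposition \ref{cuspidal} applies.
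\end{proof}

For part 2) we need a local estimate, of the kind used by Flexor and Oesterl\'e \cite{FO}.

\begin{lemma}\label{formal}
A finite subgroup $G$ of $E_1(K_v)$ has order at most $l^2d$.
\end{lemma}

\begin{proof}
We identify $E_1(K_v)$ with the maximal ideal of the ring of integers $\mathcal O_v$ by means of the formal group of $E$, and we normalize $v$ so that $v(K_v^*)=\Z$. Suppose that $G$ has exponent $l^{i+1}>1$. Its subgroup $G'$ killed by $l^i$ has index at most $l^2$. The series $[l^i](U)$ vanishes on $G'$, so it is divisible in $\mathcal O_v[[U]]$ by $\prod_{g\in G'}(U-g)$. If $y\in G$ is not in $G'$, we deduce that $v([l^i](y))\ge\#G'$. But $[l^i](y)$ has order $l$, so its valuation is at most $v(l)/(l-1)\le d$ by \cite[Theorem IV.6.1]{Sil}.
\end{proof}

\begin{proof}[Proof of part 2)]
Let $W$ be $E(K)_\tors$ under the first assumption, and the part of $E(K)_\tors$ prime to $l$ under the second. In both cases $l\le\nu_l(K)\le w+1$. If the reduction fails to be split multiplicative at some $v$ above $l$, Lemma \ref{formal} gives
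\[
\#W\le4\bigl(1+\sqrt{w+1}\bigr)^2(w+1)^2d.
\]

Suppose then that the reduction is split multiplicative at every $v$ above $l$. Write $W\simeq\Z/N_1\Z\times\Z/N_0\Z$ with $N_1\mid N_0$. By the Weil pairing, $K$ contains the $N_1$-th roots of unity, so $N_1\le w$. Likewise $W\cap E_0(K_v)$ is isomorphic to a group of roots of unity of $K_v$, and has order at most $w$. (Under the second assumption, these groups have order prime to $l$ and inject in the residue field.)

Let $P_0\in W$ have order $N_0$. The subgroups $\Z P_0\cap E_0(K_v)$, for $v$ above $l$, generate a cyclic group $F$ of order at most $w!$. Let $P$ be the image of $P_0$ in $E/F$. Its order $N$ is at least $N_0/w!$.

We claim that $P$ is transverse at $l$. The curve $E/F$ has split multiplicative reduction above $l$. Over an algebraic closure of $K_v$, the isogeny $E\to E/F$ is induced by a non-zero power map between the Tate uniformizations, so it maps the classes of units onto the classes of units. If $iP$ is the class of a unit, then $iP_0$ therefore differs from the class of a unit by an element of $F$. That class lies in $\Z P_0\cap E_0(K_v)\subset F$. Hence $iP_0\in F$ and $iP=0$, which proves the claim.

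By Proposition \ref{cuspidal}, either $N\le4$ or $N\ll d(\log3d)^3$. Since $\#W=N_0N_1\le w\cdot w!\cdot N$, the proof is complete.
\end{proof}

\end{document}
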